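\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tO}{\widetilde O}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wcon}{\stackrel{\mathcal D}{\longrightarrow}}

\title{Efficient estimation for semiparametric varying-coefficient partially linear models at every level of smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Composite quantile regression estimates the parametric part of a varying-coefficient partially linear model with an efficiency of at least $86.4\%$ relative to a two-step least-squares method. We determine the best possible asymptotic variance in this model, and we attain it without knowing the error distribution. Let the index variable have dimension $d$, let the coefficient functions have H\"older smoothness $s$, and let the regression of the parametric covariates on the other covariates have smoothness $t$. If $s+t\le d/2$, no estimator has a locally uniform root-$n$ limit throughout the model. If $s+t>d/2$ and $s>d/4$, our estimator attains the classical semiparametric bound for every error density with finite Fisher information. No moment or symmetry condition is needed. The threshold $d/4$ is sharp. At and below it, root-$n$ estimation remains possible, but the classical bound is in general unattainable, even when the error density and the design are known. For error densities with finite higher-order Fisher information, the optimal variance is an explicit step function of $s$ with possible jumps at $d/4,d/6,d/8,\dots$, and our estimator attains it on every step. We also obtain a curve estimator that loses nothing to least squares and a selection rule with the oracle property.
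\end{abstract}

\section{Introduction}\label{s1}

Semiparametric regression lets some covariate effects be unknown functions while the others are summarized by a few coefficients. A widely used example is the varying-coefficient partially linear model
\begin{equation}\label{model}
Y=X^T\alpha(U)+Z^T\beta+\eps .
\end{equation}
Here $U\in[0,1]^d$, $X=(1,X_1,\dots,X_{d_1})^T$ and $Z\in\mathbb R^{d_2}$ are covariates, and $\alpha=(\alpha_0,\dots,\alpha_{d_1})^T$ is a vector of unknown functions. The error $\eps$ is independent of $(U,X,Z)$ and has an unknown distribution $F$. We observe $n$ independent copies of $(U,X,Z,Y)$.

Least-squares methods for (\ref{model}) were developed by Fan and Huang \cite{FH} and Ahmad, Leelahanon and Li \cite{ALL}, among others. Kai, Li and Zou \cite{KLZ} proposed semiparametric composite quantile regression (semi-CQR) for $d=1$ and twice differentiable $\alpha$. They showed that, when many quantiles are used, its efficiency relative to a two-step least-squares estimator is at least $86.4\%$ for $\beta$ and $88.9\%$ for the varying coefficients. They suggested data-driven weights as a way to gain more.

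Full adaptation to $F$, in the sense of Bickel \cite{Bickel}, was achieved in the partially linear model by Cuzick \cite{Cuzick}, Schick \cite{Schick} and Bhattacharya and Zhao \cite{BZ}; the last paper does without a finite error variance. Yu, Mammen and Park \cite{YMP} and Yang and Park \cite{YP} gave efficient estimators in additive and varying-coefficient versions. These works concern smooth nuisance functions.

Another line of work asks how little smoothness suffices. Ritov and Bickel \cite{RB} showed that information bounds can fail without any. For functionals such as the expected conditional covariance, with nuisance functions of smoothness $s$ and $t$, the root-$n$ rate requires $s+t\ge d/2$ \cite{R09}, and the classical bound is attained once $s+t>d/2$ \cite{R08,LMNR,MBKW}. Zhang, Liu and Zhang \cite{ZLZ} recently extended the higher-order methods to implicitly defined treatment effects. One might therefore expect that in (\ref{model}), too, the classical bound holds wherever the root-$n$ rate does. This turns out to be false.

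This paper has three parts: (a) lower bounds at every level of smoothness; (b) an estimator that attains them and adapts to $F$; (c) consequences for curve estimation and variable selection. In Section \ref{s2} we define matrices $J_1\succeq J_2\succeq\cdots$, of which $J_1$ is the classical efficient information. Sections \ref{s2} and \ref{s3} together show that, for $s+t>d/2$, the optimal asymptotic covariance is
\begin{equation}\label{main}
J_m^{-1},\qquad m=\max\{1,\lfloor d/(2s)\rfloor\}.
\end{equation}
The lower bound assumes that $F$ has finite Fisher information of orders $1,\dots,m$; the upper bound needs only order one. For $d=1$, the classical bound is thus reached for all $s>1/2$ with no smoothness of the design, and for all $s>1/4$ if $t\ge1/4$. To our knowledge, both the attainability on the whole range $s>d/4$, $s+t>d/2$ and the larger bounds for $s\le d/4$ are new.

Several of our tools are borrowed. Projecting a score off higher derivatives of the likelihood goes back to Bhattacharyya \cite{Bhat}, and it is an established device for reducing bias \cite{WL96,MSZ,BJW}. What we add is that the smoothness dictates the order of the projection and that the resulting loss is unavoidable. Removing nonlinear bias by products of independent estimates comes from the theory of higher-order influence functions \cite{R08,LMNR}; see also \cite{BJNW}. Our criterion for estimating a score is that of Cox \cite{Cox}; see also \cite{FKXS}. The idea that a rough mean can imitate noise appears in Wang, Brown, Cai and Levine \cite{WBCL}. Theorem \ref{thm22} adapts the construction of Robins et al.\ \cite{R09}.

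Section \ref{s4} treats variable selection, Section \ref{s5} gives two exact numerical examples, and Section \ref{s6} lists what remains open. The regularity conditions and all proofs are in Section \ref{s7}.

\section{Semiparametric efficiency bounds}\label{s2}

We begin with the design. Suppose that $X$ takes values in a known bounded set $\mathcal X$, which may be finite. Let $\cP_j$ be the space of polynomials of degree at most $j$, viewed as functions on $\mathcal X$. Let $p_j(x)$ be a basis of monomials for $\cP_j$, with $p_1(x)=x$ and $p_j$ a subvector of $p_{j+1}$. Put
\[
\Pi_j(U)=E\{p_j(X)p_j(X)^T\mid U\}^{-1}E\{p_j(X)Z^T\mid U\},\qquad Z^{[j]}=\Pi_j(U)^Tp_j(X).
\]
For a fixed integer $m\ge1$, define
\begin{equation}\label{Dj}
D_j=Z^{[j+1]}-Z^{[j]}\quad(1\le j<m),\qquad D_m=Z-Z^{[m]},\qquad \Sigma_j=E(D_jD_j^T).
\end{equation}
Given $U$, the $D_j$ are mutually orthogonal and $D_j$ is orthogonal to $\cP_j$. Their sum is $\tilde Z=Z-Z^{[1]}$, so $\sum_j\Sigma_j=\Sigma:=E(\tilde Z\tilde Z^T)$.

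We next turn to the error. Let $Q(\psi)=2E\psi'(\eps)-E\psi^2(\eps)$ and
\begin{equation}\label{Ijm}
I_{j,m}=\sup\bigl\{Q(\psi):\ \psi\in C_c^\infty(\mathbb R),\ E\psi^{(l)}(\eps)=0\text{ for }j<l\le m\bigr\}.
\end{equation}
These numbers are defined for every $F$ and increase with $j$. The last one, $I_{m,m}$, is the Fisher information $I(F)$. It equals $\int (f')^2/f$ if $F$ has an absolutely continuous density $f$, and is infinite otherwise \cite[Section 4.4]{Huber}. If $\ell_l=f^{(l)}/f$ is in $L^2(F)$ for $l\le m$, then by Lemma \ref{lem1}
\begin{equation}\label{dual}
I_{j,m}=\min_{c}E\Bigl\{\ell_1(\eps)-\sum_{l=j+1}^mc_l\ell_l(\eps)\Bigr\}^2 .
\end{equation}
The \emph{information of order $m$} is
\begin{equation}\label{Jm}
J_m=\sum_{j=1}^mI_{j,m}\Sigma_j .
\end{equation}
In particular, $J_1=I(F)\Sigma$. If $\sigma^2=\Var(\eps)$ is finite and positive, Lemma \ref{lem1}(b) with $\psi(x)=(x-E\eps)/\sigma^2$ gives $I_{j,m}\ge\sigma^{-2}$. Hence $J_m^{-1}$ never exceeds $\sigma^2\Sigma^{-1}$, the covariance of profile least squares \cite{FH}.

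Let $G$ denote the law of $(U,X,Z)$. Let $\cM=\cM(s,t,m,L)$ be the set of triples $(\alpha,\beta,G)$ satisfying conditions (C1)--(C3) of Section \ref{s7}. In brief, the covariates are bounded and nondegenerate, $\alpha$ lies in a H\"older ball of order $s>0$ and radius $L$, and $\Pi_1,\dots,\Pi_m$ lie in a H\"older ball of order $t\ge0$. No other feature of $G$ has to be smooth.

An estimator $\check\beta$ has the \emph{locally uniform limit} $\cL$ at a point of $\cM$ if $\sqrt n(\check\beta-\beta_n)\wcon\cL$ along every sequence $(\alpha_n,\beta_n,G_n)$ in $\cM$ converging to that point. Here $\alpha_n$ converges uniformly and $G_n$ in total variation. In the next two theorems the estimator may use the true $F$.

\begin{theorem}\label{thm21}
Let $F$ satisfy \textup{(C4)}. Let $(\alpha^0,\beta^0,G)\in\cM$, where $\alpha^0$ has H\"older norm less than $L$. Let $\check\beta$ be any estimator and $a\in\mathbb R^{d_2}$.
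\begin{enumerate}
\item[(a)] If $m=1$ or $ms<d/2$, then for every $r>0$,
\[
\lim_{A\to\infty}\liminf_{n\to\infty}\ \sup E\min\bigl[n\{a^T(\check\beta-\beta)\}^2,A\bigr]\ \ge\ a^TJ_m^{-1}a,
\]
where the supremum is over $(\alpha,\beta,G)\in\cM$ with $\|\alpha-\alpha^0\|_\infty+|\beta-\beta^0|\le r$ and $G$ held fixed.
\item[(b)] If $m=1$ or $ms\le d/2$, and $\check\beta$ has the locally uniform limit $\cL$ at $(\alpha^0,\beta^0,G)$, then the variance of $a^Tx$ under $\cL(dx)$ is at least $a^TJ_m^{-1}a$. Only sequences with $G_n=G$ are used.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm22}
Let $I(F)<\infty$ and $t>0$, and let $L$ be large enough. If $s+t\le d/2$, there is a point of $\cM$ at which no estimator has a locally uniform limit. If $s+t<d/2$, no estimator is root-$n$ consistent uniformly over $\cM$.
\end{theorem}

\begin{remark}
The reason for Theorem \ref{thm21} is as follows. Between neighboring design points, $\alpha$ can move by about $n^{-s/d}$, and such movements act like independent random coefficients. If $ls\le d/2$, their $l$th moments can be changed by a multiple of $n^{-1/2}$. This creates nuisance scores $p(X)\ell_l(\eps)$ with $p\in\cP_l$, which for $l\ge2$ are absent from the classical tangent space.
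\end{remark}

\begin{remark}
There is no loss, that is, $J_m=J_1$ for all $m$, in three cases: when $d_1=0$, when $E(Z\mid U,X)$ is linear in $X$, and when the errors are normal. In the first two cases $D_j=0$ for $j<m$. In the third, the $\ell_l$ are orthogonal Hermite polynomials. In general,
\[
J_2=J_1-\frac{(E\ell_1\ell_2)^2}{E\ell_2^2}\,\Sigma_1 .
\]
\end{remark}

\section{Semiparametric adaptive estimation}\label{s3}

We now construct an estimator with covariance $J_m^{-1}$. It depends on $m$, but not otherwise on $s$, $t$, $L$ or $F$. Write $W=(X^T,Z^T)^T$ and
\[
N=\lceil\log n\rceil,\qquad k=\bigl\lceil e^{\sqrt{\log n}}\bigr\rceil,\qquad M=4d(m+1)-1,\qquad\rho=n^{-1/(M+1)} .
\]
Divide $[0,1]^d$ into $\lfloor(n/k)^{1/d}\rfloor^d$ congruent cubes of side $h$, called cells. A cell $B$ has center $u_B$. In any formula involving an observation, $B$ is the cell containing its $U$.

Split the sample into five parts, of which the first four have size $\lfloor n/N\rfloor$. Let $\PP_a$ denote the average over part $a$. Let $\cF$ be the set of real trigonometric polynomials
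\[
\psi(x)=\sum_{|r|\le N^2}c_re^{irx/N},\qquad\sum_r|c_r|\le N .
\]
The procedure has three stages. If a step cannot be carried out, we set $\hat\beta=0$; this event will have probability tending to zero.

In the first stage we compute initial estimates. For each cell, let $\tilde\theta_B=(\tilde\alpha_B^T,\tilde\beta_B^T)^T$ minimize $\sum_i\log\cosh(Y_i-W_i^T\theta)$ over the observations of part 1 with $|U_i-u_B|\le n^{-1/(2d)}$. Put $R=Y-W^T\tilde\theta_B$. Then choose $\phi\in\cF$ such that
\begin{equation}\label{phi}
\PP_2\,\phi^{(l)}(R)=1\{l=1\},\qquad0\le l\le M .
\end{equation}
The bounded variable $\phi(R)$ will follow a nearly linear model, whatever the tails of $F$.

In the second stage we run regressions within cells. Let $v(U)$ be the vector of monomials of degree at most $d$ in $(U-u_B)/h$. Put $X^*=v(U)\otimes X$ and $W^*=(X^{*T},Z^T)^T$. To regress $y$ on $x$, we start from $\gamma_0=0$ and take $N^3$ steps of
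\begin{equation}\label{sgd}
\gamma_r=\gamma_{r-1}+N^{-1}\operatorname{ave}_r\{x(y-x^T\gamma_{r-1})\}.
\end{equation}
Each average is over a fresh batch of $\lfloor k/N^5\rfloor$ observations of part 3 from the cell. This recursion has almost no bias.

We regress $\phi(R)$ on $W^*$ independently $M$ times and call the results $\hat\Delta^{(1)}_B,\dots,\hat\Delta^{(M)}_B$. Their $X^*$ components are denoted by $\hat\Delta^{(r)}_{B,X}$. For each $j\le m$ we also regress $Z$ on $v(U)\otimes p_j(X)$. Substituting the fitted functions for $Z^{[j]}$ in (\ref{Dj}) gives $\hat D_j$.

In the third stage we estimate the scores and solve for $\beta$. Define
\[
T\psi(y;x_1,\dots,x_M)=\sum_{l=0}^M\frac{(-1)^l}{l!}\,\psi^{(l)}(y)\,x_1\cdots x_l .
\]
If the $x_r$ are independent with a common mean $x$, Taylor's formula gives
\begin{equation}\label{taylor}
|E\,T\psi(y;x_1,\dots,x_M)-\psi(y-x)|\le\|\psi^{(M+1)}\|_\infty|x|^{M+1}.
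\end{equation}
Put $\Lambda(\psi)=\PP_4T\psi(R;W^{*T}\hat\Delta^{(1)}_B,\dots,W^{*T}\hat\Delta^{(M)}_B)$. For $j\le m$, let $\hat\psi_j$ maximize $\PP_4\{2\psi'(R)-\psi^2(R)\}$ over $\psi\in\cF$, subject to
\begin{equation}\label{constr}
\Lambda(\psi)=0,\qquad\Lambda(\psi^{(l)})=0\quad(j<l\le m).
\end{equation}
The estimating function is
\[
S(b)=\PP_5\sum_{j=1}^m\hat D_j\,T\hat\psi_j\bigl(Y-X^T\tilde\alpha_B-Z^Tb;\ X^{*T}\hat\Delta^{(1)}_{B,X},\dots,X^{*T}\hat\Delta^{(M)}_{B,X}\bigr).
\]
Let $\tilde\beta$ be $\tilde\beta_B$ for one fixed cell. We define $\hat\beta$ as the root of $S$ in the ball $|b-\tilde\beta|\le2\rho$, and we put $\hat J=-\partial S(\hat\beta)/\partial b^T$.

\begin{theorem}\label{thm31}
Let $(m+1)s>d/2$ and $s+t>d/2$, and let $F$ be any distribution. The following hold along every sequence of points of $\cM$.
\begin{enumerate}
\item[(a)] $\hat\beta-\beta=O_p(n^{-1/2})$. If $I_{1,m}=\infty$, then $\hat\beta-\beta=o_p(n^{-1/2})$.
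\item[(b)] If $I(F)<\infty$, then $\hat J-J_m\to0$ in probability and
\[
\sqrt n\,J_m^{1/2}(\hat\beta-\beta)\wcon N(0,\Id).
\]
For $t=0$, part \textup{(b)} is asserted for sequences with $G$ fixed.
\end{enumerate}
\end{theorem}

The value of $m$ in (\ref{main}) satisfies the hypotheses of both Theorem \ref{thm21}(b) and Theorem \ref{thm31}. Also, $J_m$ is continuous in $G$ on $\cM$. So for $t>0$ and $s+t>d/2$, the estimator $\hat\beta$ has the locally uniform limit $N(0,J_m^{-1})$, and under (C4) no such limit has a smaller covariance. Unless $2ms=d$ with $m\ge2$, it is also locally asymptotically minimax among all estimators, by Theorem \ref{thm21}(a).

We now compare $\hat\beta$ with semi-CQR, taking $m=1$. Kai, Li and Zou \cite[Section 3]{KLZ} compute efficiencies when $X_1,\dots,X_{d_1}$ and $Z$ have mean zero given $U$. Put $A(U)=E(ZZ^T\mid U)$, $\bar A=EA(U)$ and $C(U)=E(\tilde Z\tilde Z^T\mid U)$. With $q$ quantiles, their asymptotic covariance is
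\begin{equation}\label{cqr}
R_2(q)\,\bar A^{-1}E(AC^{-1}A)\bar A^{-1},\qquad R_2(q)=\frac{\Var\{\sum_{i=1}^q1(\eps\le c_i)\}}{\{\sum_{i=1}^qf(c_i)\}^2},
\end{equation}
where $c_i=F^{-1}\{i/(q+1)\}$. Their least-squares benchmark has $\sigma^2$ in place of $R_2(q)$.

Since $E\{1(\eps\le c_i)\ell_1(\eps)\}=f(c_i)$, the Cauchy--Schwarz inequality gives $R_2(q)\ge1/I(F)$. Expanding $E\{(A-\bar A\Sigma^{-1}C)C^{-1}(A-\bar A\Sigma^{-1}C)^T\}\succeq0$ gives $E(AC^{-1}A)\succeq\bar A\Sigma^{-1}\bar A$. Thus $\hat\beta$ has relative efficiency at least one against semi-CQR for every $q$, and against both least-squares estimators. Example \ref{ex2} shows that the gain over semi-CQR can be arbitrarily large, even for normal errors.

The estimated score also improves the curve estimates. Let $d=m=1$ and $\hat a=\PP_4\hat\psi_1'(R)$. For the observations of part 5, form
\[
Y^*=X^T\tilde\alpha_B+\hat\psi_1(Y-X^T\tilde\alpha_B-Z^T\hat\beta)/\hat a .
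\]
Fit $Y^*$ on $X$ by local linear least squares at a point $u\in(0,1)$. Use a bounded symmetric kernel density $K$ of compact support and a bandwidth $h_0\asymp n^{-1/5}$. Let $\hat\alpha_+(u)$ be the resulting estimate of $\alpha_+(u)=(\alpha_1(u),\dots,\alpha_{d_1}(u))^T$. Write $\mu_2=\int x^2K(x)\,dx$ and $\nu_0=\int K^2$.

\begin{theorem}\label{thm32}
Assume \textup{(C1)}, \textup{(C2)} and $I(F)<\infty$. Let $\alpha$ be twice continuously differentiable, and let $f_U$ and $E(XX^T\mid U=\cdot)$ be continuous at $u$. Then
\[
\sqrt{nh_0}\Bigl\{\hat\alpha_+(u)-\alpha_+(u)-\frac{\mu_2h_0^2}{2}\alpha_+''(u)\Bigr\}\wcon N\Bigl(0,\ \frac{\nu_0}{I(F)f_U(u)}\Var\{(X_1,\dots,X_{d_1})^T\mid U=u\}^{-1}\Bigr).
\]
\end{theorem}

The bias is that of semi-CQR, and $1/I(F)$ replaces $R_2(q)$ in the variance. At the optimal bandwidths, the efficiency relative to least squares is $\{\sigma^2I(F)\}^{4/5}\ge1$, in place of the lower bound $88.9\%$. Adaptive curve estimators of this type are known under other assumptions \cite{CWY,YSS}; we record Theorem \ref{thm32} as a by-product.

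\section{Variable selection}\label{s4}

Sparsity can be obtained from $\hat\beta$ and $\hat J$ alone, in the spirit of the least-squares approximation of Wang and Leng \cite{WLeng}. Let $\mathcal A=\{j:\beta_j\ne0\}$ and $\hat{\mathcal A}=\{j:|\hat\beta_j|>\lambda_n\}$. Define $\hat\beta^{\rm sel}$ to be zero outside $\hat{\mathcal A}$, and
\[
\hat\beta^{\rm sel}_{\hat{\mathcal A}}=(\hat J_{\hat{\mathcal A}\hat{\mathcal A}})^{-1}(\hat J\hat\beta)_{\hat{\mathcal A}} .
\]

\begin{theorem}[Oracle property]\label{thm41}
Fix a point of $\cM$ and assume the conditions of Theorem \ref{thm31}\textup{(b)}. If $\lambda_n\to0$ and $\sqrt n\lambda_n\to\infty$, then $P(\hat{\mathcal A}=\mathcal A)\to1$ and
\[
\sqrt n(\hat\beta^{\rm sel}_{\mathcal A}-\beta_{\mathcal A})\wcon N\bigl(0,\{(J_m)_{\mathcal A\mathcal A}\}^{-1}\bigr).
\]
\end{theorem}

The decomposition (\ref{Dj}) acts on each coordinate of $Z$ separately. Hence $(J_m)_{\mathcal A\mathcal A}$ is the information of order $m$ in the true submodel, and the oracle being matched is the efficient one.

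\section{Numerical examples}\label{s5}

Both examples are exact calculations with $d_1=d_2=1$.

\begin{example}\label{ex1}
Let $X_1$ be uniform on $[-1,1]$ and independent of $U$, and let $Z=X_1^2$. The $\Pi_j$ are constant, so $t$ may be taken as large as we like. We have $D_1=\tilde Z=X_1^2-1/3$ and $D_j=0$ for $j>1$, so $J_m=(4/45)I_{1,m}$.

Take the extreme-value density $f(x)=\exp(x-e^x)$. Then $e^\eps$ is standard exponential, and $\ell_l(\eps)$ is a polynomial of degree $l$ in $e^\eps$ with mean zero. Thus $\ell_1,\dots,\ell_m$ span the same space as the orthonormal Laguerre polynomials $L_1,\dots,L_m$ in $e^\eps$. Integration by parts gives $E\{\eps\ell_l(\eps)\}=-1\{l=1\}$. By (\ref{dual}), the projection of $\eps$ on this space therefore has squared norm $1/I_{1,m}$. Since $E\{\eps L_r(e^\eps)\}=-1/r$, we obtain
\[
J_m^{-1}=\frac{45}{4}\Bigl(1+\frac1{2^2}+\dots+\frac1{m^2}\Bigr).
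\]
As $s$ decreases, the optimal variance climbs from the classical bound to the least-squares variance $(45/4)(\pi^2/6)$:
\begin{center}
\begin{tabular}{lccccc}
\hline
$s/d$ & $(1/4,\infty)$ & $(1/6,1/4]$ & $(1/8,1/6]$ & $(1/10,1/8]$ & $\to0$\\
$J_m^{-1}/J_1^{-1}$ & 1 & 1.250 & 1.361 & 1.424 & 1.645\\
\hline
\end{tabular}
\end{center}
\end{example}

\begin{example}\label{ex2}
Let $U$ be uniform on $[0,1]$. Given $U$, let $X_1$ and $Z$ be symmetric random signs with correlation $cU$, where $0<c<1$. Then $A(U)=1$ and $C(U)=1-c^2U^2$. The ratio of the semi-CQR variance (\ref{cqr}) to $J_1^{-1}$ is
\[
R_2(q)I(F)\,\Bigl(1-\frac{c^2}{3}\Bigr)\frac{1}{2c}\log\frac{1+c}{1-c}.
\]
It tends to infinity as $c\to1$, for every $q$ and every $F$ with finite Fisher information.
\end{example}

\section{Discussion}\label{s6}

Some questions remain. For $m\ge2$, the lower bound uses finite Fisher information of orders up to $m$. Theorem \ref{thm31} does not need this, but we have not proved that it is optimal without it. At a jump point $s=d/(2m)$ with $m\ge2$, we identify the best locally uniform limit. For arbitrary estimators we only place the local minimax risk there between the values given by $J_{m-1}^{-1}$ and $J_m^{-1}$. We have not studied a data-driven choice of $m$.

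We assume that $X$ is bounded, whereas \cite{KLZ} state this only for $Z$. When $s>d/2$, an unbounded $X$ with $|X|^2$ uniformly integrable given $U$ can be handled by keeping the observations with $|X|\le A$. Theorem \ref{thm31} with $m=1$ and $t=0$ applies to this subsample for large $A$, and the covariance tends to $J_1^{-1}$ as $A\to\infty$.

Finally, our sample splitting and tuning sequences were chosen to keep the proofs simple. We make no claim about their behavior at moderate sample sizes.

\section{Proofs}\label{s7}

The class $\cM(s,t,m,L)$ is defined by the first three conditions below. The fourth is used only for lower bounds.
\begin{enumerate}
\item[(C1)] $U$ has a density on $[0,1]^d$ with $L^{-1}\le f_U\le L$. Also $X\in\mathcal X$ and $|Z|\le L$.
\item[(C2)] The eigenvalues of $E(WW^T\mid U)$ and $E\{p_m(X)p_m(X)^T\mid U\}$ are at least $L^{-1}$.
\item[(C3)] The entries of $\alpha$ have H\"older norm of order $s$ at most $L$. If $t>0$, the entries of $\Pi_1,\dots,\Pi_m$ have H\"older norm of order $t$ at most $L$.
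\item[(C4)] $F$ has a density $f$ with $f^{(m-1)}$ locally absolutely continuous, and $\ell_l=f^{(l)}/f\in L^2(F)$ for $1\le l\le m$.
\end{enumerate}
Under (C4), each $f^{(l)}$ vanishes almost everywhere on $\{f=0\}$, so $f^{(l)}=\ell_lf$ is integrable. Throughout, $F$ is fixed. Constants $C,c>0$ may depend on $F,L,\mathcal X,s,t,m$ and the dimensions. We first give four lemmas.

\begin{lemma}\label{lem1}
Let $F$ be any distribution.
\begin{enumerate}
\item[(a)] There are $\chi_0,\dots,\chi_M\in C_c^\infty$ with $E\chi_l^{(r)}(\eps)=1\{l=r\}$ for $0\le l,r\le M$.
\item[(b)] The supremum \textup{(\ref{Ijm})} is positive. It is unchanged if $C_c^\infty$ is replaced by the smooth functions in $L^2(F)$ whose derivatives of positive order are bounded.
\item[(c)] For $\chi\in C_c^\infty$ there are real trigonometric polynomials $\chi_{(n)}$, with the frequencies allowed in $\cF$ and $\sum|c_r|=O(1)$, such that $\chi_{(n)}^{(l)}\to\chi^{(l)}$ boundedly and pointwise for each $l$.
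\item[(d)] Under \textup{(C4)}, formula \textup{(\ref{dual})} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the functionals $\chi\mapsto E\chi^{(r)}(\eps)$ were linearly dependent. Taking Fourier transforms, a nonzero polynomial times the characteristic function of $F$ would vanish identically. This is impossible near the origin, so a dual system exists.

(b) A small positive multiple of $\chi_1$ is feasible and has $Q>0$. Given $\psi$ in the larger class, multiply it by $\chi(x/A)$, where $\chi\in C_c^\infty$ equals one near zero. As $A\to\infty$, the product converges to $\psi$ in $L^2(F)$, and its derivatives converge boundedly and pointwise. Subtracting $o(1)$ multiples of the $\chi_l$ restores the constraints.

(c) Take the Riemann sums of the Fourier inversion integral over $[-N,N]$ with mesh $1/N$.

(d) For $\psi\in C_c^\infty$ we have $E\psi^{(l)}=(-1)^lE\psi\ell_l$. The functions in $C_c^\infty$ orthogonal to $\ell_{j+1},\dots,\ell_m$ are dense in the orthogonal complement of these finitely many elements of $L^2(F)$. The maximum of $-2E\psi\ell_1-E\psi^2$ over that complement is (\ref{dual}).
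\end{proof}

\begin{lemma}\label{lem2}
For $|\tau|\le\tau_n$, let $Q_{n,\tau}$ be a mixture of laws of the sample over points of $\cM$ with $a^T\beta=a^T\beta^0+\tau/\sqrt n$. Suppose that its density is continuously differentiable in $\tau$, as an element of $L^1$, with Fisher information at most $\cI$.
\begin{enumerate}
\item[(a)] If $\tau_n\ge A$, then for any estimator the supremum of $E\min[n\{a^T(\check\beta-\beta)\}^2,4A^2]$ over the points with $|\tau|\le A$ is at least $(\cI+\pi^2/A^2)^{-1}$.
\item[(b)] Suppose that $\tau_n\ge\tau_0>0$ and that the points with $|\tau|\le\tau_0$ converge uniformly to a point at which $\check\beta$ has the locally uniform limit $\cL$. Then the law $\cL_a$ of $a^Tx$ under $\cL$ has $I(\cL_a)\le\cI$. In particular, its variance is at least $1/\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\hat\tau=\sqrt n\,a^T(\check\beta-\beta^0)$. The van Trees inequality \cite{GL} states that the Bayes quadratic risk is at least the reciprocal of the sum of the average Fisher information and the Fisher information of the prior. For (a), apply it to $\hat\tau$ clipped to $[-A,A]$, with the prior $A^{-1}\cos^2\{\pi\tau/(2A)\}$. The information of this prior is $\pi^2/A^2$.

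For (b), let $g\in C_c^\infty$ and $0<\tau\le\tau_0$. By the Cauchy--Schwarz inequality,
\[
|E_\tau g(\hat\tau)-E_0g(\hat\tau)|\le\int_0^\tau\{\cI\,E_{\tau'}g^2(\hat\tau)\}^{1/2}\,d\tau' .
\]
Under $Q_{n,\tau}$ we have $\hat\tau-\tau\wcon\cL_a$. Let $n\to\infty$, divide by $\tau$ and let $\tau\to0$. This gives $(\int g'\,d\cL_a)^2\le\cI\int g^2\,d\cL_a$, so $I(\cL_a)\le\cI$. The variance bound follows from Lemma \ref{lem1}(b) with $\psi$ linear.
\end{proof}

\begin{lemma}\label{lem3}
Let $g$ be smooth with $\|g^{(p+1)}\|_\infty\le A$, and let $e$ be a random variable with $|e|\le r\le1$. If $|Eg^{(l)}(e)|\le\gamma$ for $l_0\le l\le p$, then $|g^{(l)}(0)|\le C_p(Ar^{p+1-l}+\gamma)$ for $l_0\le l\le p$.
\end{lemma}

\begin{proof}
Taylor's formula gives $|g^{(l)}(0)|\le\gamma+\sum_{i=1}^{p-l}r^i|g^{(l+i)}(0)|+Ar^{p+1-l}$. Use downward induction on $l$.
\end{proof}

\begin{lemma}\label{lem4}
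Suppose that $|x|\le C$, $|y|\le N^C$ and $\Gamma=E(xx^T)\succeq c\,\Id$. Let $\gamma=\Gamma^{-1}E(xy)$, and let $\hat\gamma$ be the output of \textup{(\ref{sgd})} on independent copies of $(x,y)$. Then, for large $n$,
\[
|\hat\gamma|\le N^{C'},\qquad|E\hat\gamma-\gamma|\le n^{-2},\qquad E|\hat\gamma-\gamma|^2\le N^{C'}/k .
\]
\end{lemma}

\begin{proof}
Let $H_r=\Id-N^{-1}\operatorname{ave}_r(xx^T)$ and $\zeta_r=\operatorname{ave}_r\{x(y-x^T\gamma)\}$. Then
\[
\gamma_r-\gamma=H_r(\gamma_{r-1}-\gamma)+\zeta_r/N .
\]
For large $n$ we have $0\preceq H_r\preceq\Id$, which gives the first bound. The batches are independent and $E\zeta_r=0$, so $E\hat\gamma-\gamma=-(\Id-\Gamma/N)^{N^3}\gamma$. This is $O(N^Ce^{-cN^2})$. Finally,
\[
|\hat\gamma-\gamma|\le|H_{N^3}\cdots H_1\gamma|+N^{-1}\sum_r|\zeta_r| .
\]
Since $EH_r^2\preceq EH_r\preceq(1-c/N)\Id$, the first term has second moment at most $e^{-cN^2}|\gamma|^2$. Each $\zeta_r$ has second moment at most $N^{C'}/k$.
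\end{proof}

\begin{proof}[Proof of Theorem \ref{thm21}]
Let $a\ne0$ and $b=J_m^{-1}a/(a^TJ_m^{-1}a)$, and put $\beta_\tau=\beta^0+\tau b/\sqrt n$. Then $a^Tb=1$ and $b^TJ_mb=1/(a^TJ_m^{-1}a)$. By Lemma \ref{lem2}, it suffices to construct, for each $\eta\in(0,1/2)$, a family with information at most $b^TJ_mb+C\eta+o(1)$. Here $C$ must not depend on $\eta$.

If $m=1$, take $\alpha=\alpha^0-\tau n^{-1/2}\Pi(u)b$ for $|\tau|\le n^{1/4}$, where $\Pi$ is a smooth $L^2$ approximation to $\Pi_1$. The information is $I(F)E\{b^TZ-X^T\Pi(U)b\}^2$, which is arbitrarily close to $b^TJ_1b$. From now on let $ms\le d/2$.

\emph{The least favorable score.} By (\ref{dual}), there are functions $\psi_j^*=-\ell_1+\sum_{l>j}c_{jl}\ell_l$ with $E\psi_j^{*2}=I_{j,m}$. The variable $\sum_jb^TD_j\psi_j^*(\eps)$ has second moment $b^TJ_mb$. It equals
\[
-b^TZ\,\ell_1+b^TZ^{[1]}\ell_1+\sum_{l=2}^m\ell_l\sum_{j<l}c_{jl}\,b^TD_j .
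\]
For fixed $U$, the coefficient of $\ell_l$ after the first term belongs to $\cP_l$. Because $X$ contains the constant one, this coefficient is a homogeneous polynomial of degree $l$ in $X$. Hence, with multi-indices $\gamma$ and bounded functions $g_\gamma$,
\begin{equation}\label{lfs}
\sum_jb^TD_j\psi_j^*(\eps)=-b^TZ\,\ell_1(\eps)+\sum_{1\le|\gamma|\le m}g_\gamma(U)X^\gamma\ell_{|\gamma|}(\eps).
\end{equation}

\emph{The mixture.} In this proof and the next, the cells $B$ have side $h=1/\lceil(n/\eta)^{1/d}\rceil$. Let $r_B$ be the number of the $U_i$ in $B$. Since $P(r_B=r)\le(Lnh^d)^r/r!$ and $nh^d\le\eta$, for each constant $C$ we have
\begin{equation}\label{multi}
n^{-1}\sum_BE\bigl[C^{r_B}1\{r_B\ge2\}\bigr]\le C'\eta .
\end{equation}
Take a smooth function with values in $[0,1]$ and compact support in the open unit cube, equal to one on a set of volume at least $1-\eta$. Rescale it to each cell and call the resulting function $\omega(u)$. Then $P\{\omega(U)\ne1\}\le L\eta$.

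Let $\kappa\in C_c^\infty(\mathbb R^{d_1+1})$ be a density, and let $\upsilon$ be the uniform density on a cube containing its support. Put $\nu=(1-\eta)\kappa+\eta\upsilon$. On the cell $B$ set
\[
\alpha(u)=\alpha^0(u)+\delta\,\omega(u)\xi_B,\qquad\delta=c_\eta h^s .
\]
If $c_\eta$ is small, then $\alpha$ satisfies (C3) for all $\xi_B$ in the support of $\upsilon$. Let $g_{\gamma,B}$ be the Lebesgue average of $g_\gamma$ over $B$. Draw the $\xi_B$ independently from the densities
\[
\nu_{B,\tau}=\nu+\tau n^{-1/2}\sum_{1\le|\gamma|\le m}\delta^{-|\gamma|}g_{\gamma,B}\,\partial^\gamma\kappa .
\]
These integrate to one. They are at least $(1-\eta)\kappa$ for $|\tau|\le\tau_n=c'_\eta\sqrt n\,\delta^m$, with $c'_\eta$ small. Note that $\tau_n\to\infty$ if $ms<d/2$, and that $\tau_n$ stays bounded away from zero if $ms=d/2$. Under $\nu_{B,\tau}$, the ratio $\kappa/\nu_{B,\tau}$ has mean one and variance at most $2\eta$.

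\emph{The information.} Given the covariates, different cells are independent. The responses in $B$ have density $\int\nu_{B,\tau}(\xi)\prod_if(\eps_i)\,d\xi$, where
\[
\eps_i=y_i-X_i^T\alpha^0(U_i)-Z_i^T\beta_\tau-\delta\,\omega(U_i)X_i^T\xi .
\]
Differentiate in $\tau$ and integrate by parts in $\xi$. Both operations are valid in $L^1(dy)$ because $f,\dots,f^{(m)}$ are integrable. The derivative is $n^{-1/2}\int w\,\nu_{B,\tau}\prod_if(\eps_i)\,d\xi$, where
\[
w=-\sum_ib^TZ_i\,\ell_1(\eps_i)+\frac{\kappa(\xi)}{\nu_{B,\tau}(\xi)}\sum_\gamma g_{\gamma,B}G_\gamma,\qquad G_\gamma=\frac{(-\delta)^{-|\gamma|}\,\partial_\xi^\gamma\prod_if(\eps_i)}{\prod_if(\eps_i)} .
\]
The score of the cell is thus $n^{-1/2}E(w\mid y)$, and its information is at most $Ew^2/n$. In this expectation the $\eps_i$ are independent with law $F$ and are independent of $\xi$.

By Leibniz's rule, $G_\gamma$ is a sum of $r_B^{|\gamma|}$ terms. Each term is a bounded coefficient times a product of at most $m$ factors $\ell_l(\eps_i)$ with distinct $i$. So $Ew^2\le C^{r_B}$, and by (\ref{multi}) the cells with $r_B\ge2$ contribute at most $C\eta$.

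If $r_B=1$, then $G_\gamma=\omega(U)^{|\gamma|}X^\gamma\ell_{|\gamma|}(\eps)$. Replacing $\kappa/\nu_{B,\tau}$ by one changes $Ew^2$ by at most $C\eta$. On average over the design, these cells therefore contribute at most
\[
E\Bigl\{-b^TZ\,\ell_1(\eps)+\sum_\gamma g_{\gamma,B}\,\omega(U)^{|\gamma|}X^\gamma\ell_{|\gamma|}(\eps)\Bigr\}^2+C\eta .
\]
The cell averages $g_{\gamma,B}$ converge to $g_\gamma$ in $L^2$. By (\ref{lfs}), the last display is at most $b^TJ_mb+C\eta+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm22}]
At the base point, take $\alpha=0$ and $\beta=0$. Let $U$, $X$ and $Z$ be independent, with $U$ uniform, $E\{p_m(X)p_m(X)^T\}$ nonsingular and $Z$ uniform on $\{-1,1\}^{d_2}$. Choose $L$ so large that the bounds in (C1) and (C2) are strict.

Use $h$, $\omega$, $\kappa$ and $\nu$ as above, now with $\xi$ scalar. Put $\delta=c_\eta h^s$, $\delta'=c_\eta h^t$ and $\beta_1=\tau/\sqrt n$. On the cell $B$, set $\alpha_0=\delta\omega\xi_B$, and let the sign $Z_1$ have conditional mean $\delta'\omega(U)\lambda_B$ given the other covariates. Here $\lambda_B=\pm1$. This conditional mean is the only nonzero entry of each $\Pi_j$. Hence all these points lie in $\cM$ for small $c_\eta$ and large $n$, and for bounded $\tau$ they converge uniformly to the base point.

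Draw the pairs $(\lambda_B,\xi_B)$ independently from the density
\[
\tfrac12\{\nu(\xi)+\tau n^{-1/2}(\delta\delta')^{-1}\lambda\,\kappa'(\xi)\}.
\]
It is at least $(1-\eta)\kappa/2$ for $|\tau|\le\tau_n=c'_\eta\sqrt n\,\delta\delta'$. If $s+t<d/2$, then $\tau_n\to\infty$. If $s+t=d/2$, then $\tau_n$ stays bounded away from zero.

Consider a cell with $r$ points. Write $z_i$ for the values of $Z_1$ and $\omega_i=\omega(U_i)$. Let $e_0(z)$ and $e_1(z)$ be the averages over $\lambda=\pm1$ of $\prod_i(1+\delta'\lambda\omega_iz_i)$ and of $(\lambda/\delta')\prod_i(1+\delta'\lambda\omega_iz_i)$, respectively. For $\delta'\le1/2$ we have $e_0\ge2^{-r}$ and $|e_1|\le r2^r$. The joint density of $(z,\xi)$ is $2^{-r}\nu_{z,\tau}(\xi)$, where
\[
\nu_{z,\tau}=e_0\nu+\tau n^{-1/2}\delta^{-1}e_1\kappa'\ \ge\ (1-\eta)e_0\kappa .
\]
Treat $(z,y)$ as the data in the cell and integrate by parts as before. The information is at most $Ew^2/n$, with
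\[
w=-\sum_iz_i\ell_1(\eps_i)+e_1(z)\frac{\kappa(\xi)}{\nu_{z,\tau}(\xi)}\sum_i\omega_i\ell_1(\eps_i).
\]
The bounds above give $Ew^2\le C^r$. For $r=1$ we have $e_0=1$ and $e_1=\omega z$, so $w=z\ell_1(\eps)(\omega^2\kappa/\nu_{z,\tau}-1)$. In that case $Ew^2\le I(F)(1\{\omega\ne1\}+2\eta)$. By (\ref{multi}), the total information is at most $C\eta$.

Since $\eta$ is arbitrary, Lemma \ref{lem2}(b) would force a locally uniform limit to satisfy $I(\cL_a)=0$, with $a$ the first unit vector. This contradicts Lemma \ref{lem1}(b). If $s+t<d/2$, Lemma \ref{lem2}(a) shows that the maximal risk truncated at $4A^2$ has lower limit at least $A^2/\pi^2$ for every $A$. For a uniformly root-$n$ consistent estimator, that lower limit would be $o(A^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm31}]
We return to the cells of Section \ref{s3}, for which $h^d\asymp k/n$. All bounds are uniform over $\cM$. We write $\tO(x)$ for $O(k^Cx)$ and $\tO_p(x)$ for $O_p(k^Cx)$. Note that $N^C=o(k^c)$ and $k^C=o(n^c)$. Expectations of estimated functions are taken with those functions held fixed.

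Shifting $\eps$ and $\alpha_0$ by opposite constants, we may assume that $E\tanh\eps=0$. Decreasing $s$ and $t$ if necessary, we may also assume that $s/d\le1/2+1/(M+1)$ and $t\le d$; the hypotheses are preserved. With $\delta_s=n^{-s/d}$ and $\delta_t=n^{-t/d}$, we then have
\begin{equation}\label{rates}
\rho^{M+1}=n^{-1},\qquad\rho n^{-1/2}\le\delta_s\le\rho,\qquad\delta_s\delta_t+\delta_s^{m+1}=O(n^{-1/2-c}).
\end{equation}

\emph{Step 1: the initial estimates.} Let $\theta(u)=(\alpha(u)^T,\beta^T)^T$ and $s'=\min(s,1)$. With probability tending to one, every window contains at least $cn^{1/2}/N$ observations. Condition on the $U_i$ and apply Hoeffding's inequality with a union bound over cells.

The gradient of the averaged loss at $\theta(u_B)$ is then $O(n^{-s'/(2d)}+Nn^{-1/4})$. Choose $A$ with $P(|\eps|\le A)\ge1/2$. On the unit ball around $\theta(u_B)$, the Hessian is at least a constant times the average of $WW^T1\{|\eps|\le A\}$. By (C2), this is at least $c\,\Id$. Convexity gives, with probability tending to one,
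\begin{equation}\label{pilot}
\max_B\sup_{u\in B}|\tilde\theta_B-\theta(u)|\le C(n^{-s'/(2d)}+Nn^{-1/4})\le\rho .
\end{equation}
The last inequality holds because $s'>1/(2m+2)$. We condition on part 1 and on this event. Then $R=\eps+e$, where $e=W^T\{\theta(U)-\tilde\theta_B\}$ is independent of $\eps$ and $|e|\le C\rho$.

\emph{Step 2: the function $\phi$.} Apply Chebyshev's inequality to each of the $2N^2+1$ exponentials spanning $\cF$, and use linearity. This gives, uniformly in $\psi\in\cF$ and $l\le M$,
\[
\PP_2\psi^{(l)}(R)=E\psi^{(l)}(\eps+e)+\tO_p(n^{-1/2})=E\psi^{(l)}(\eps)+\tO_p(\rho).
\]
All later statements that are uniform over $\cF$ are obtained in the same way. By Lemma \ref{lem1}(a) and (c), the matrix with entries $\PP_2\chi_{l,(n)}^{(r)}(R)$ tends to the identity. So (\ref{phi}) has a solution in $\cF$ with probability tending to one.

Let $g(y)=E\phi(\eps+y)$ and $c_0=g(0)$. By (\ref{phi}), $c_0=\tO_p(\rho)$. Lemma \ref{lem3}, applied to $g(y)-y$ with $l_0=1$ and $p=M$, shows that the $l$th derivative of this function at zero is $\tO_p(\rho^{M+1-l}+n^{-1/2})$. By Taylor's formula and (\ref{rates}),
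\begin{equation}\label{linear}
g(y)=c_0+y+\tO_p(\delta_s)\qquad\text{uniformly for }|y|\le C\rho .
\end{equation}
We now also condition on part 2, in an event of probability tending to one on which these bounds hold with $\tO$ in place of $\tO_p$. Put $\eps^*=\eps-c_0$, and let $\alpha^*$ be $\alpha$ with $c_0$ added to $\alpha_0$. The model holds with $(\alpha^*,\eps^*)$, and (\ref{linear}) becomes
\begin{equation}\label{linear2}
E\{\phi(R)\mid U,W\}=X^T\{\alpha^*(U)-\tilde\alpha_B\}+Z^T(\beta-\tilde\beta_B)+\tO(\delta_s).
\end{equation}

\emph{Step 3: the regressions within cells.} With probability tending to one, every cell contains at least $ck/N$ observations of part 3. This exceeds the $(M+m)k/N^2$ that we need. Condition on the cell labels of part 3 and on this event. The observations used in $B$ are then independent draws from the law given $U\in B$.

Let $E_B$ denote expectation over a new observation from that law. By (C1) and (C2), the Gram matrices of $W^*$ and $v(U)\otimes p_j(X)$ under $E_B$ have eigenvalues at least $c$. So Lemma \ref{lem4} applies. Moreover, changing the conditional mean of a response by at most $x$ changes its population regression coefficient by $O(x)$.

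The right side of (\ref{linear2}) is $\tO(\rho)$. Replacing $\alpha^*$ by its Taylor polynomial at $u_B$ turns it into a linear function of $W^*$, with error $\tO(\delta_s)$. It follows that the common mean $\bar\Delta_B=(\bar\Delta_{B,X}^T,\bar\Delta_{B,Z}^T)^T$ of the $\hat\Delta_B^{(r)}$ is $\tO(\rho)$, and that
\begin{equation}\label{zeta}
\begin{gathered}
X^T\{\alpha^*(U)-\tilde\alpha_B\}-X^{*T}\bar\Delta_{B,X}=X^T\zeta(U),\\
\|\zeta\|_\infty+\max_B|\beta-\tilde\beta_B-\bar\Delta_{B,Z}|=\tO(\delta_s),
\end{gathered}
\end{equation}
for some vector function $\zeta$ of $U$ alone.

Let $\bar Z^{[j]}$ be the projection of $Z$ on the span of $v(U)\otimes p_j(X)$ under $E_B$. Define $\bar D_j$ from these as in (\ref{Dj}), and put $\bar\Sigma_j=E(\bar D_j\bar D_j^T)$. The $\bar D_j$ are bounded, and under $E_B$ they are orthogonal to each other and to $X^*$. Hence $E(\bar D_jZ^T)=\bar\Sigma_j$, and $\sum_j\bar\Sigma_j\succeq\Sigma\succeq L^{-1}\Id$.

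Since $\bar Z^{[j]}$ is also the projection of $Z^{[j]}$, Taylor's formula for $\Pi_j$ gives
\begin{equation}\label{Dbar}
|\bar D_j-D_j|=\tO(\delta_t).
\end{equation}
Thus $\bar\Sigma_j-\Sigma_j\to0$ if $t>0$. If $t=0$ and $G$ is fixed, the same convergence follows by approximating $\Pi_j$ in $L^2$ by continuous functions.

By Lemma \ref{lem4}, $\hat D_j$ and $\hat\Delta_B^{(r)}$ are bounded by $N^C$. At every covariate value, with expectation over part 3,
\begin{equation}\label{aux}
E\hat D_j=\bar D_j+O(n^{-2}),\qquad E|\hat D_j-\bar D_j|^2+E|\hat\Delta_B^{(r)}|^2\le N^C/k .
\end{equation}
Finally, let $\Gamma$ be a function of one observation and of the second-stage estimates in its cell. These estimates are independent across cells, and each cell has probability at most $Lh^d$. Conditioning on part 3 gives, for $a=4,5$,
\begin{equation}\label{var}
E|\PP_a\Gamma-E\Gamma|^2\le\frac{CN}{n}E|\Gamma|^2+\frac{Ck}{n}\max_BE|E_B\Gamma|^2 .
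\end{equation}

\emph{Step 4: the estimated scores.} By (\ref{zeta}), $R-W^{*T}\bar\Delta_B=\eps^*+e^*$, where $e^*=\tO(\delta_s)$ is a function of the covariates. From (\ref{taylor}), (\ref{rates}) and (\ref{var}) we get, uniformly in $\psi\in\cF$ and $l\le m$,
\[
\Lambda(\psi^{(l)})=E\psi^{(l)}(\eps^*+e^*)+\tO_p(n^{-1/2})=E\psi^{(l)}(\eps)+\tO_p(\rho).
\]
Apply Lemma \ref{lem3} to $y\mapsto E\hat\psi_j(\eps^*+y)$ and use (\ref{constr}). This yields
\begin{equation}\label{orth}
\begin{aligned}
E\hat\psi_j^{(l)}(\eps^*)&=\tO_p(\delta_s^{m+1-l}+n^{-1/2})\qquad(j<l\le m),\\
E\hat\psi_j(\eps^*)&=\tO_p(\delta_s+n^{-1/2}).
\end{aligned}
\end{equation}

The criterion maximized by $\hat\psi_j$ equals $Q(\psi)+\tO_p(\rho)$, uniformly over $\cF$. Take any $\psi$ that is feasible in (\ref{Ijm}), and its approximation $\psi_{(n)}$ from Lemma \ref{lem1}(c). Subtract $o_p(1)$ multiples of $\chi_{l,(n)}$, $j<l\le m$, and then a constant equal to $E\psi(\eps)+o_p(1)$. In this way we can satisfy (\ref{constr}) while staying in $\cF$. Centering does not decrease $Q$, so
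\begin{equation}\label{Qlow}
Q(\hat\psi_j)\ge Q(\psi)-o_p(1).
\end{equation}
Put $H_j=E\hat\psi_j'(\eps^*)$ and $V_j=\Var\hat\psi_j(\eps^*)$, so that $Q(\hat\psi_j)=2H_j-V_j+o_p(1)$. By (\ref{Qlow}) and Lemma \ref{lem1}(b), we have $H_j\ge c$ and $V_j\le2H_j$ with probability tending to one. If $I_{j,m}=\infty$, then $H_j\to\infty$ in probability.

Suppose that $I_{j,m}<\infty$. The function $\hat\psi_j-\sum_{j<l\le m}\{E\hat\psi_j^{(l)}(\eps)\}\chi_l$ satisfies the constraints in (\ref{Ijm}) exactly, and the subtracted coefficients are $\tO_p(\rho)$. By Lemma \ref{lem1}(b), for each fixed $x>0$,
\[
2xH_j-x^2V_j\le I_{j,m}+o_p(1).
\]
By (\ref{Qlow}), equality holds up to $o_p(1)$ at $x=1$. Eliminating $V_j$ gives $2x(1-x)H_j\le(1-x^2)I_{j,m}+o_p(1)$. Letting $x\to1$ from either side, we conclude that
\begin{equation}\label{HV}
H_j\to I_{j,m}\quad\text{and}\quad V_j\to I_{j,m}\quad\text{in probability}.
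\end{equation}

\emph{Step 5: the estimating function at $\beta$.} For $\psi\in\cF$, put $\psi^\circ=\psi-E\psi(\eps^*)$. In this step $T\psi^\circ$ has the arguments that appear in $S(\beta)$. Its first argument is $\eps^*+X^T\{\alpha^*(U)-\tilde\alpha_B\}=\eps^*+\tO(\rho)$, so
\begin{equation}\label{Texp}
T\psi^\circ=\psi^\circ(\eps^*)-\psi'(\eps^*)X^{*T}\hat\Delta^{(1)}_{B,X}+O\bigl(N^C|\hat\Delta^{(1)}_B||\hat\Delta^{(2)}_B|\bigr)+\tO(\rho).
\end{equation}
Let $\Gamma=\hat D_jT\psi^\circ-\bar D_j\psi^\circ(\eps^*)$ for a nonrandom $\psi$. By (\ref{aux}) and (\ref{Texp}), $E|\Gamma|^2\le N^C/k$. Since $E\psi^\circ(\eps^*)=0$ and $E_B(\bar D_jX^{*T})=0$,
\[
E_B\Gamma=-E\psi'(\eps^*)\,E_B\{(\hat D_j-\bar D_j)X^{*T}\}\hat\Delta^{(1)}_{B,X}+O\bigl(N^C|\hat\Delta^{(1)}_B||\hat\Delta^{(2)}_B|\bigr)+\tO(\rho).
\]
The first two terms are each products of two independent small factors. Hence $E|E_B\Gamma|^2\le N^C/k^2$. By (\ref{var}) and linearity, uniformly over $\cF$,
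\begin{equation}\label{fluct}
\PP_5\hat D_jT\psi^\circ=\PP_5\bar D_j\psi^\circ(\eps^*)+\mu_j(\psi)+O_p\{N^C(nk)^{-1/2}\},
\end{equation}
where $\mu_j(\psi)=E(\hat D_jT\psi^\circ)$ is a linear functional that does not depend on parts 3--5.

The estimates $\hat D_j$ are independent of the $\hat\Delta_B^{(r)}$. By (\ref{taylor}), (\ref{zeta}) and (\ref{aux}),
\begin{align*}
\mu_j(\psi)&=E\bigl[\bar D_j\psi^\circ\{\eps^*+X^T\zeta(U)\}\bigr]+\tO(n^{-1})\\
&=\sum_{l=1}^m\frac{E\psi^{(l)}(\eps^*)}{l!}\,E\bigl[\bar D_j\{X^T\zeta(U)\}^l\bigr]+\tO(\delta_s^{m+1}+n^{-1}).
\end{align*}
Now substitute $\psi=\hat\psi_j$. For $l\le j$, the variable $D_j$ is orthogonal to $\{X^T\zeta(U)\}^l$ given $U$. By (\ref{Dbar}), the $l$th term is then $\tO(\delta_t\delta_s)$. For $l>j$, the $l$th term is $\tO_p(\delta_s^{m+1}+\delta_sn^{-1/2})$ by (\ref{orth}). Hence $\mu_j(\hat\psi_j)=O_p(n^{-1/2-c})$ by (\ref{rates}).

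The remaining constant part of $\hat\psi_j$ contributes $E\hat\psi_j(\eps^*)\,\PP_5\hat D_j$ to $S(\beta)$. By (\ref{aux}) and (\ref{var}), $\PP_5\hat D_j=\tO_p(n^{-1/2})$. So by (\ref{orth}) this contribution is also $O_p(n^{-1/2-c})$. Altogether,
\begin{equation}\label{Sbeta}
S(\beta)=\PP_5\sum_j\bar D_j\hat\psi_j^\circ(\eps^*)+O_p(n^{-1/2}k^{-1/4}).
\end{equation}

\emph{Step 6: conclusion.} Let $H=\sum_jH_j\bar\Sigma_j$, so that $H\succeq c\,\Id$ with probability tending to one. Differentiating $S$ replaces $T\hat\psi_j$ by $-Z^TT\hat\psi_j'$. For $|b-\beta|\le3\rho$ we have $T\hat\psi_j'=\hat\psi_j'(\eps^*)+O(N^C|\hat\Delta^{(1)}_B|)+\tO(\rho)$. By (\ref{aux}), Markov's inequality and $E(\bar D_jZ^T)=\bar\Sigma_j$,
\[
\sup_{|b-\beta|\le3\rho}\bigl|\partial S(b)/\partial b^T+H\bigr|=O_p(k^{-1/4}).
\]
Also $S(\beta)=O_p(N^Cn^{-1/2})$, by (\ref{Sbeta}). With probability tending to one, the map $b\mapsto b+H^{-1}S(b)$ is therefore a contraction on $|b-\beta|\le3\rho$ and sends the ball $|b-\beta|\le\rho$ into itself. As $|\tilde\beta-\beta|\le\rho$, the root $\hat\beta$ exists and is unique. The last two displays give
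\[
\hat\beta-\beta=H^{-1}\,\PP_5\sum_j\bar D_j\hat\psi_j^\circ(\eps^*)+o_p(n^{-1/2}).
\]
Given parts 1--4, the average is over $n\{1-o(1)\}$ independent, identically distributed, centered vectors. They are bounded by $N^C$ and have covariance $\sum_jV_j\bar\Sigma_j\preceq2H$. Chebyshev's inequality proves (a), since $I_{1,m}=\infty$ implies $H^{-1}\to0$. If $I(F)<\infty$, then both $H$ and this covariance are $J_m+o_p(1)$ by (\ref{HV}). Lyapunov's theorem proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm32}]
Theorem \ref{thm31} applies with $t=0$. By (\ref{pilot}), $e_i=X_i^T\{\alpha(U_i)-\tilde\alpha_B\}$ is $\tO_p(n^{-1/4})$ uniformly in $i$. Likewise $\hat a=E\hat\psi_1'(\eps)+\tO_p(n^{-1/4})$. Using $\hat\beta-\beta=O_p(n^{-1/2})$ and Taylor's formula, we get uniformly in $i$
\[
Y_i^*=X_i^T\alpha(U_i)+E\hat\psi_1(\eps)/\hat a+\xi_i+\tO_p(n^{-1/2}),
\]
where
\[
\hat a\,\xi_i=\hat\psi_1(\eps_i)-E\hat\psi_1(\eps)+e_i\{\hat\psi_1'(\eps_i)-E\hat\psi_1'(\eps)\}.
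\]
The constant term affects only the fitted intercept. The local linear weights have absolute sum $O_p(1)$, so the remainder contributes $o_p\{(nh_0)^{-1/2}\}$.

Given parts 1--4 and the covariates, the $\xi_i$ are independent, centered and bounded by $N^C$. By (\ref{HV}), their variances tend uniformly to $1/I(F)$. The normalized local Gram matrix converges to $f_U(u)\operatorname{diag}(1,\mu_2)\otimes E(XX^T\mid U=u)$. A second-order expansion of $\alpha$ and Lyapunov's theorem now give the stated bias, and the covariance $\nu_0\{I(F)f_U(u)\}^{-1}E(XX^T\mid U=u)^{-1}$ for the full coefficient vector. Its lower right block is the matrix in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm41}]
Root-$n$ consistency and the conditions on $\lambda_n$ give $P(\hat{\mathcal A}=\mathcal A)\to1$. On this event,
\[
\hat\beta^{\rm sel}_{\mathcal A}-\beta_{\mathcal A}=(\hat J_{\mathcal A\mathcal A})^{-1}\{\hat J(\hat\beta-\beta)\}_{\mathcal A}.
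\]
By Theorem \ref{thm31}(b), $\hat J\to J_m$ in probability and $\sqrt n\,\hat J(\hat\beta-\beta)\wcon N(0,J_m)$. The result follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALL} Ahmad, I., Leelahanon, S. and Li, Q. (2005). Efficient estimation of a semiparametric partially linear varying coefficient model. \emph{Ann. Statist.} \textbf{33} 258--283.
\bibitem{BZ} Bhattacharya, P. K. and Zhao, P.-L. (1997). Semiparametric inference in a partial linear model. \emph{Ann. Statist.} \textbf{25} 244--262.
\bibitem{Bhat} Bhattacharyya, A. (1946). On some analogues of the amount of information and their use in statistical estimation. \emph{Sankhy\=a} \textbf{8} 1--14.
\bibitem{Bickel} Bickel, P. J. (1982). On adaptive estimation. \emph{Ann. Statist.} \textbf{10} 647--671.
\bibitem{BJNW} Bonhomme, S., Jochmans, K., Newey, W. K. and Weidner, M. (2026). Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.
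\bibitem{BJW} Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.
\bibitem{CWY} Chen, Y., Wang, Q. and Yao, W. (2015). Adaptive estimation for varying coefficient models. \emph{J. Multivariate Anal.} \textbf{137} 17--31.
\bibitem{Cox} Cox, D. D. (1985). A penalty method for nonparametric estimation of the logarithmic derivative of a density function. \emph{Ann. Inst. Statist. Math.} \textbf{37} 271--288.
\bibitem{Cuzick} Cuzick, J. (1992). Efficient estimates in semiparametric additive regression models with unknown error distribution. \emph{Ann. Statist.} \textbf{20} 1129--1136.
\bibitem{FH} Fan, J. and Huang, T. (2005). Profile likelihood inferences on semiparametric varying-coefficient partially linear models. \emph{Bernoulli} \textbf{11} 1031--1057.
\bibitem{FKXS} Feng, O. Y., Kao, Y.-C., Xu, M. and Samworth, R. J. (2024). Optimal convex $M$-estimation via score matching. arXiv:2403.16688.
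\bibitem{GL} Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: A Bayesian Cram\'er--Rao bound. \emph{Bernoulli} \textbf{1} 59--79.
\bibitem{Huber} Huber, P. J. (1981). \emph{Robust Statistics}. Wiley, New York.
\bibitem{KLZ} Kai, B., Li, R. and Zou, H. (2011). New efficient estimation and variable selection methods for semiparametric varying-coefficient partially linear models. \emph{Ann. Statist.} \textbf{39} 305--332.
\bibitem{LMNR} Liu, L., Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.
\bibitem{MSZ} Mackey, L., Syrgkanis, V. and Zadik, I. (2018). Orthogonal machine learning: Power and limitations. \emph{Proc. Mach. Learn. Res.} \textbf{80} 3375--3383.
\bibitem{MBKW} McClean, A., Balakrishnan, S., Kennedy, E. H. and Wasserman, L. (2024). Double cross-fit doubly robust estimators: Beyond series regression. arXiv:2403.15175.
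\bibitem{RB} Ritov, Y. and Bickel, P. J. (1990). Achieving information bounds in non and semiparametric models. \emph{Ann. Statist.} \textbf{18} 925--938.
\bibitem{R08} Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} \textbf{2} 335--421.
\bibitem{R09} Robins, J., Tchetgen Tchetgen, E., Li, L. and van der Vaart, A. (2009). Semiparametric minimax rates. \emph{Electron. J. Stat.} \textbf{3} 1305--1321.
\bibitem{Schick} Schick, A. (1993). On efficient estimation in regression models. \emph{Ann. Statist.} \textbf{21} 1486--1521.
\bibitem{WLeng} Wang, H. and Leng, C. (2007). Unified LASSO estimation by least squares approximation. \emph{J. Amer. Statist. Assoc.} \textbf{102} 1039--1048.
\bibitem{WBCL} Wang, L., Brown, L. D., Cai, T. T. and Levine, M. (2008). Effect of mean on variance function estimation in nonparametric regression. \emph{Ann. Statist.} \textbf{36} 646--664.
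\bibitem{WL96} Waterman, R. P. and Lindsay, B. G. (1996). Projected score methods for approximating conditional scores. \emph{Biometrika} \textbf{83} 1--13.
\bibitem{YP} Yang, S. J. and Park, B. U. (2014). Efficient estimation for partially linear varying coefficient models when coefficient functions have different smoothing variables. \emph{J. Multivariate Anal.} \textbf{126} 100--113.
\bibitem{YSS} Young, E. H., Shah, R. D. and Samworth, R. J. (2026). Outrigger local polynomial regression. arXiv:2603.11282.
\bibitem{YMP} Yu, K., Mammen, E. and Park, B. U. (2011). Semi-parametric regression: Efficiency gains from modeling the nonparametric part. \emph{Bernoulli} \textbf{17} 736--748.
\bibitem{ZLZ} Zhang, Y., Liu, L. and Zhang, Z. (2026). Higher-order debiased estimators for general treatment models. arXiv:2606.01706.
\end{thebibliography}

\end{document}
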